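\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\de}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}

\title[The electrostatic persistence length]{Persistence length of Brownian paths perturbed by a screened Coulomb repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider three-dimensional Brownian paths with a repulsive Debye--H\"uckel pair potential of strength $\alpha$ and screening length $\xi$, the standard model of a flexible charged polymer. We prove that as $\xi\to\infty$ the path converges to the worm-like chain on the length scale $\frac14\alpha^{1/3}\xi^2(\log\xi)^{-2/3}$. This gives the exact asymptotics of the mean square displacement on that scale. It also establishes the quadratic law of Odijk, Skolnick, Fixman, Khokhlov and Khachaturian for the electrostatic persistence length, including the constant.
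\end{abstract}

\maketitle

\section{Introduction}

Many models of polymer physics and quantum theory lead to path measures
\[
\hat\bbP(\mathrm dx)\propto\exp\Big(\alpha\int_0^T\!\!\int_0^TW(\|x_t-x_s\|,|t-s|)\de t\de s\Big)\bbP(\mathrm dx),
\]
where $\bbP$ is Wiener measure. A basic question is how the pair potential $W$ changes the mean square displacement. For attractive potentials the Gaussian correlation inequality gives strong bounds, as shown by Betz, Schmidt and Sellke \cite{BSS}, who point out that comparable tools are missing in the repulsive case. Schmidt and Sellke \cite{SS} have since obtained lower bounds for self-repelling random walks. Their method uses GKS inequalities and applies to polynomial potentials, whose force does not decay with the distance.

This paper treats the repulsion
\begin{equation}\label{eq:V}
V(r)=\frac{\alpha\,\e^{-r/\xi}}{1+r}
\end{equation}
in three dimensions. It is the Debye--H\"uckel potential, regularized at the origin. The path then describes a flexible charged polymer in a salt solution, and the screening length $\xi$ is large when there is little salt. The repulsion stretches and stiffens the polymer. The distance over which the polymer remembers its direction is called the \emph{electrostatic persistence length}.

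The dependence of this length on $\xi$ has been debated for decades. Odijk \cite{Od} and Skolnick and Fixman \cite{SF} computed the energy needed to bend a charged rod. They found the value $\alpha\xi^2/(4v^2)$, where $v$ is the length per unit charge. Khokhlov and Khachaturian \cite{KK} proposed that the same law holds for a completely flexible chain, with $v$ given by the local stretching described in \cite{dG}. Barrat and Joanny \cite{BJ} argued that thermal fluctuations invalidate this computation and that the growth is only linear in $\xi$; see also \cite{Do}. The quadratic law is supported by \cite{LW,EMY}, and the question has recently been revisited by scaling arguments and large simulations \cite{RGJ,GJR}. We know of no rigorous result on it. The closest one is due to Li and Mueller \cite{LM}. They show that without screening the radius of gyration lies between multiples of $T(\log T)^{-2/3}$ and $T(\log T)^{1/3}$.

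We prove that the quadratic law is asymptotically exact, with $v=(\alpha\log\xi)^{1/3}$, and we identify the scaling limit of the whole path. This is Theorem \ref{thm:main}. The difficulty is that the path has no stiffness of its own. Its energy per screening length is of order $\xi$, up to logarithms, while the bending energy that has to be isolated is of order one.

The proof has two parts. Theorem \ref{thm:local} shows that the path is locally straight, with nearly optimal error bounds. In place of a correlation inequality it uses reflections that increase all relevant distances. Such reflections go back to the polygon flips of Erd\H os and Sz.-Nagy \cite{Na} and to the unfolding argument of Hammersley and Welsh \cite{HW}. Theorem \ref{thm:dir} computes the diffusion constant of the direction from an exact integration by parts formula for the torque. The fluctuations of the torque are too large to be bounded term by term. They cancel because the path can twist about its own axis, in the spirit of the Mermin--Wagner theorem \cite{MW}.

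Section 2 contains the definitions and statements. Sections 3 and 4 prove the two intermediate theorems, and Section 5 deduces the main result. The appendix records a property of the limit process.

\section{Definitions and Results}

Fix $\alpha>0$ and $S>0$. All limits are taken as $\xi\to\infty$. Put
\[
\La=\log\xi,\qquad v=(\alpha\La)^{1/3},\qquad L_p=\frac{\alpha\xi^2}{4v^2},\qquad T_p=\frac{L_p}v=\frac{\xi^2}{4\La},\qquad T=ST_p .
\]
Let $\bbP$ be Wiener measure on $C([0,T];\bbR^3)$, let $(\cF_t)$ be the natural filtration, and write $x_{s,t}=x_t-x_s$. The measure of interest is
\begin{equation}\label{eq:full}
\hat\bbP_{\xi,T}(\mathrm dx)\propto\exp\Big(-\iint_{0\le s<t\le T}V(\|x_{s,t}\|)\de s\de t\Big)\bbP(\mathrm dx).
\end{equation}

Constants $c,C>0$ depend only on $\alpha$ and $S$ and may change from line to line. We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le\La^CB$ for large $\xi$. The bounds implied by $o(\cdot)$ are deterministic. The function $V$ is decreasing and convex, and for $k=0,1,2$,
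\begin{equation}\label{eq:Vk}
|V^{(k)}(r)|\le C(1+r)^{-k-1}\ \ (r\ge0),\qquad |V^{(k)}(r)|\ge c(1+r)^{-k-1}\ \ (r\le10\xi).
\end{equation}

We call $t-s$ the \emph{lag} of a pair $s<t$. Most of the work concerns a model in which pairs with a large lag do not interact.

\begin{definition}
Let $\tau=\xi\La^4$ and
\[
H(x)=\iint_{0<t-s\le\tau}V(\|x_{s,t}\|)\de s\de t,\qquad P(\mathrm dx)\propto\e^{-H(x)}\bbP(\mathrm dx).
\]
The \textbf{blocks} are the intervals $I_i=[(i-1)\tau,i\tau]\cap[0,T]$, and $u_i$ is the unit vector in the direction of the increment of $x$ over $I_i$. The \textbf{bulk} is $[\xi^{1.35},T-\xi^{1.35}]$.
\end{definition}

Expectation under $P$ is denoted by $E$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has $P$-probability $O(\xi^{-k})$ for every $k$. By Markov's inequality, the conditional probability of the complement given a $\sigma$-field is then w.o.p.\ smaller than any power of $\xi$.

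The first tool says that a typical path cannot be improved much by a simple modification.

\begin{lemma}\label{lem:comp}
Let $\lambda\ge0$.
\begin{enumerate}
\item If $\Phi$ preserves $\bbP$, then $P(H(x)-H(\Phi x)\ge\lambda)\le\e^{-\lambda}$.
\item Let $I$ be an interval, $G$ a function of the increments in $I$, and $g:I\to\bbR^3$ a path with $g'\in L^2$. Let $x^g$ be the path obtained by replacing the increments in $I$ with those of $g+\beta$, where $\beta$ is an independent Brownian motion. Let $\mathsf E$ denote the average over $\beta$. With $P$-probability at least $1-\e^{-\lambda}$,
\[
G(x)+H(x)\le\mathsf E\Big[H(x^g)+\frac12\int_I\|g'\|^2\Big]+\log\bbP(\e^G)+\lambda .
\]
The same holds for an independent random $g$, if $\mathsf E$ also averages over $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $E\e^{H-H\circ\Phi}=1$. For (2), condition on the increments outside $I$, and let $Z$ be the conditional $\bbP$-mean of $\e^{-H}$. The conditional $P$-mean of $\e^{G+H}$ is $\bbP(\e^G)/Z$. The Cameron--Martin formula and Jensen's inequality give $-\log Z\le\mathsf E[H(x^g)+\frac12\int\|g'\|^2]$. Now apply Markov's inequality in both cases.
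\end{proof}

Since $\mathrm dP/\mathrm d\bbP\le\e^{\alpha T^2}$, w.o.p.\ $\sup_t\|x_t\|\le\xi^4$ and all increments of lag at most $\xi^{-100}$ are bounded by $\xi^{-40}$. As $V$ is Lipschitz, we may therefore apply the lemma to all times and directions simultaneously, by rounding them to a grid of mesh $\xi^{-100}$ and taking a union bound.

Our first result describes the path on scales up to $\tau$.

\begin{theorem}\label{thm:local}
There is $t_0=\La^C$ such that w.o.p.\ the following holds for all $s<t$ in the bulk with $t-s\le\tau$, and all blocks $I_i$ within distance $5\tau$ of $s$:
\begin{gather}
\|u_i\times x_{s,t}\|\prec(1+t-s)^{1/2},\qquad \|x_{s,t}\|-u_i\cdot x_{s,t}\prec1,\label{eq:straight}\\
\|x_{s,t}\|=(1+o(1))\,v\,(t-s)\ \text{ if }t-s\ge t_0,\qquad\|x_{s,t}\|\prec1\ \text{ otherwise}.\label{eq:speed}
\end{gather}
In particular, $\|u_i-u_{i-1}\|\prec\xi^{-1/2}$ in the bulk.
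\end{theorem}

The second result describes the change of direction over many blocks.

\begin{theorem}\label{thm:dir}
Let $n=\lfloor\xi^{0.55}\rfloor$ and $\Delta=n\tau/T_p$. Uniformly over $i$ such that $I_{i-3},\dots,I_{i+n+3}$ lie in the bulk, w.o.p.\ we have $\max_{0\le j\le n}\|u_{i+j}-u_i\|\prec\Delta^{1/2}$ and
\begin{align*}
E[u_{i+n}-u_i\mid\cF_{i\tau}]&=-\Delta u_i+o(\Delta),\\
E[(u_{i+n}-u_i)^{\otimes2}\mid\cF_{i\tau}]&=\Delta(\mathrm{Id}-u_i^{\otimes2})+o(\Delta).
\end{align*}
\end{theorem}

We apply these results to the measure \eqref{eq:full}. Let $U$ be stationary Brownian motion on the unit sphere, generated by half the spherical Laplacian, so that $U_s\cdot U_{s'}$ has mean $\e^{-|s-s'|}$. The curve $X_s=\int_0^sU_r\de r$ is the Kratky--Porod \emph{worm-like chain} with persistence length one.

\begin{theorem}\label{thm:main}
Let $\alpha,S>0$ and $T=ST_p$. Under $\hat\bbP_{\xi,T}$, as $\xi\to\infty$,
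\[
\big(L_p^{-1}x_{sT_p}\big)_{0\le s\le S}\ \longrightarrow\ (X_s)_{0\le s\le S}
\]
in distribution on $C([0,S];\bbR^3)$. Moreover,
\begin{equation}\label{eq:msd}
\hat\bbP_{\xi,T}\big(\|x_T\|^2\big)=(1+o(1))\,2L_p^2\,\big(S-1+\e^{-S}\big).
\end{equation}
\end{theorem}

\begin{remark}
By Brownian scaling, \eqref{eq:full} is equivalent to the model with potential $\alpha\xi^3\e^{-r}/(\xi^{-1}+r)$. Thus \eqref{eq:msd} is also a sharp strong coupling result for a repulsive potential of range one. The theorem concerns chains whose length is an arbitrary fixed multiple of $L_p$. We make no claim about $T\to\infty$ at fixed $\xi$, where one expects the behaviour of the self-avoiding walk.
\end{remark}

\section{Proof of Theorem \ref{thm:local}}

\subsection{A priori bounds}

For an interval $I$, let $H_I$ be the part of $H$ that comes from pairs in $I$. Let $\operatorname{len}(I)$ be the sum of the diameters of $x$ over the unit intervals $[k,k+1]$, $k\in\mathbb Z$, that meet $I$.

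\begin{lemma}\label{lem:crude}
W.o.p., for all intervals with $|I|\le30\tau$,
\begin{equation}\label{eq:crude}
H_I\le C\tau\La,\qquad\operatorname{len}(I)^2\le C(1+|I|)\tau\La .
\end{equation}
Every moment of $\sup_t\|x_t\|$ under $P$ is bounded by a power of $\xi$.
\end{lemma}

\begin{proof}
Let $I$ be a union of unit intervals with $\tau\le|I|\le31\tau$. Apply Lemma \ref{lem:comp}(2) with $g(t)=t\omega$, where $\omega$ is uniform on the sphere. Take for $G$ a small constant times the sum of the squared diameters over the unit intervals, so that $\log\bbP(\e^G)\le C\tau$.

If $[s,t]\cap I$ has length $\sigma>0$, Newton's theorem gives $\mathsf EV(\|x^g_{s,t}\|)\le\alpha\min(1,1/\sigma)$. These pairs therefore have total new energy at most $C\tau\La$, and all other pairs are unchanged. Hence $G+H_I\le C\tau\La+\lambda$ with probability at least $1-\e^{-\lambda}$. The claims follow by the Cauchy--Schwarz inequality.
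\end{proof}

Divide $[0,T]$ into \emph{cells} of equal length $\ell\in[\xi\La^{-6},2\xi\La^{-6}]$. On the event \eqref{eq:crude}, ten consecutive cells have $\operatorname{len}=o(\xi)$. If $x$ has diameter $r$ over a cell, then $\ell^2V(r)\le C\tau\La$, so
\begin{equation}\label{eq:cell}
r\ge c\,\xi\La^{-17}.
\end{equation}

\subsection{Unfolding}

Let $e$ be a unit vector and let $t_1<\dots<t_k$. To \emph{unfold} $x$ at these times, reverse the $e$-component of all increments after $t_1$, reverse it again after $t_2$, and so on. Call the result $x^*$, and call $H(x)-H(x^*)$ the \emph{gain}. For fixed parameters this map preserves $\bbP$, and there are at most $\xi^{Ck}$ rounded parameters. By Lemma \ref{lem:comp}(1), w.o.p.
\begin{equation}\label{eq:gain}
\text{every unfolding at $k$ times has gain at most }k\La^2 .
\end{equation}
The rest of this subsection is deterministic, given \eqref{eq:crude} and \eqref{eq:gain}.

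Put $y=e\cdot x$. The times $t_j$ cut an interval $[s,t]$ into parts. Suppose that the increments of $y$ over these parts alternate in sign, with total rise $A\ge0$ and total fall $B\ge0$. Then $\|x^*_{s,t}\|^2=\|x_{s,t}\|^2+4AB$, so the energy of the pair does not increase. If in addition $\|x_{s,t}\|\le\xi$, then \eqref{eq:Vk} gives
\begin{equation}\label{eq:pairgain}
V(\|x_{s,t}\|)-V(\|x^*_{s,t}\|)\ge c\,\xi^{-3}\min(AB,\xi^2).
\end{equation}

\begin{prop}\label{prop:tube}
Let $4\ell\le s<t<s'\le T-4\ell$ and $s'-s\le30\tau$. The distance $D$ from $x_t$ to the segment $[x_s,x_{s'}]$ satisfies $D\prec\xi^{3/5}$. If $t\in[\xi^{1.34},T-\xi^{1.34}]$, then $D\prec\xi^{1/2}$.
\end{prop}

\begin{proof}
Let $h=\La^{10}\xi^{3/5}$ in the first case and $h=\La^{10}\xi^{1/2}$ in the second. Suppose that $D\ge\La^{C_1}h$, where $C_1$ is a large constant.

\emph{Choice of a direction.} In a plane containing $x_t-x_s$ and $x_t-x_{s'}$ there is a unit vector whose scalar product with both is at least $D$. Both vectors have length $\prec\xi$. Turn the unit vector within the plane by at most $\La^{-C}D/\xi$, and out of the plane by at most $\pi/3$. This gives a set $\mathcal E$ of directions, of measure at least $\La^{-C}D/\xi$, on which both scalar products are at least $D/4$.

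Call a cell \emph{flat} if $y=e\cdot x$ oscillates by less than $3h$ on it. By \eqref{eq:cell}, the directions for which a given cell is flat have measure $\prec h/\xi$. If $C_1$ is large, a cell is thus flat with probability at most $\La^{-12}$ when $e$ is uniform in $\mathcal E$. Note that $\tau/\ell\le\La^{10}$. Markov's inequality and a union bound over $O(\La)$ dyadic values of $q$ give a direction $e\in\mathcal E$ such that
\begin{equation}\label{eq:flat}
\text{for all $q\ge1$, at most $q/10$ flat cells lie within distance $40q\tau$ of $t$.}
\end{equation}

\emph{Pivots.} Let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ at which $|y-y_{\sigma_j}|=h$. If the walk $(y_{\sigma_j})_j$ has a local maximum at $j\ge1$, place a \emph{pivot} at a maximizer of $y$ on $[\sigma_j,\sigma_{j+1}]$. Treat local minima in the same way. The pivots divide $[0,T]$ into alternately ascending and descending \emph{stretches}. By construction:
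\begin{itemize}
\item at a pivot, $y$ is extremal over both adjacent stretches;
\item the values of $y$ at consecutive pivots differ by at least $h$;
\item within a stretch, $y$ moves against the direction of the stretch by at most $2h$.
\end{itemize}
By \eqref{eq:crude}, a unit interval contains at most one pivot. Hence an interval $I$ with $k$ pivots satisfies
\begin{equation}\label{eq:count}
(k-1)h\le2\operatorname{len}(I).
\end{equation}

Since $D/4>2h$, there is a pivot $p_0$ in $[s,s']$. Its \emph{cluster} is the maximal sequence of consecutive pivots that contains $p_0$ and has gaps at most $\tau$. Unfold at the cluster, and let $\mathsf G$ be the gain. An interval of length at most $\tau$ that meets the cluster contains no pivot outside it. Therefore no pair increases its energy.

\emph{Inner cells.} Call the first two and the last two cells \emph{outer}, and all others \emph{inner}. Let $q$ be the number of cells occupied by the cluster. The cluster spans a time of at most $2q\tau$. Call an occupied inner cell \emph{good} if neither neighbour is flat. By \eqref{eq:flat}, the cell of $p_0$ is good, and the number of good cells is at least $\max(1,\frac45q-4)\ge q/10$.

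Let cell $j$ be inner and contain $k_j\ge1$ pivots of the cluster. Consider the pairs with one time in cell $j-2$ and the other in cell $j+2$. If $k_j\ge3$, these pairs have $A,B\ge k_jh/4$. If the cell is good, they have $A,B\ge h$. Indeed, each stretch adjacent to a pivot in cell $j$ either lies between the two times or covers a neighbouring cell, which is not flat. These sets of pairs are disjoint for different $j$, and $k_jh\le\xi$ by \eqref{eq:count}. The remaining inner cells hold at most $2q$ pivots. If $k'$ is the number of pivots of the cluster in inner cells, \eqref{eq:pairgain} therefore gives
\begin{equation}\label{eq:inner}
\mathsf G\ge c\La^{-12}\xi^{-1}h^2\,(k'+q).
\end{equation}
In particular, $k'\La^2\le\mathsf G/4$.

\emph{Outer cells.} Suppose that the first two cells contain $k_0\ge12$ pivots of the cluster, and let $t_*$ be pivot number $\lfloor k_0/2\rfloor$ among them. By \eqref{eq:crude} and \eqref{eq:count}, $t_*\ge c(k_0h)^2/(\tau\La)$. Pairs with one time in $[0,t_*]$ and the other in the third cell have $A,B\ge ck_0h$. Hence $\mathsf G\ge c\La^{-11}(k_0h)^4\xi^{-3}$. It follows, for every value of $k_0$, that
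\[
k_0\La^2\le\mathsf G/4+\La^7\xi h^{-4/3}\,\mathbf 1_{k_0>0}.
\]
The same holds for the last two cells.

By \eqref{eq:gain}, the cluster must therefore meet an outer cell, and $\mathsf G\le8\La^7\xi h^{-4/3}$. Together with \eqref{eq:inner} this gives $qh^{10/3}\le C\La^{19}\xi^2$. In the first case this contradicts $q\ge1$. In the second it contradicts $q\ge\xi^{1.34}/(4\tau)$.
\end{proof}

\begin{corollary}\label{cor:tube}
Let $I\subseteq[4\ell,T-4\ell]$ have length at most $30\tau$. The increment over any subinterval of length at least $\tau/2$ has norm at least $c\,\xi\La^3$. If $u$ is its direction, then for all $s<t$ in $I$,
\[
u\cdot x_{s,t}\ge-D,\qquad\|u\times x_{s,t}\|\le D .
\]
Here $D=\La^C\xi^{3/5}$ in general, and $D=\La^C\xi^{1/2}$ if $I\subseteq[\xi^{1.34},T-\xi^{1.34}]$.
\end{corollary}

\begin{proof}
Let $r$ be the norm of the increment. On the subinterval the path stays within $o(\xi)$ of a segment of length $r$, so it is covered by $m\le C(1+r/\xi)$ sets of diameter $\xi$. Apply the Cauchy--Schwarz inequality to the times spent in these sets during a period of length $\tau/2$. This gives $H_I\ge c\tau^2/(m\xi)$. By \eqref{eq:crude}, $m\ge c\La^3$, which is the first claim.

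The other claims follow from Proposition \ref{prop:tube} if $u$ is replaced by the direction of the increment over $I$. For the lower bound one applies the proposition also to the interval from the left end of $I$ to $t$. The two directions consequently differ by $O_\prec(D/\xi)$. As all increments in $I$ are $\prec\xi$, the claims hold for $u$ as well.
\end{proof}

Unfolding at only two times, in a tilted direction, now controls all smaller scales.

\begin{prop}\label{prop:small}
Let $s<t$ lie in $[2\xi^{1.34},T-2\xi^{1.34}]$ with $t-s\le\tau$. Let $u=u_i$ for a block within distance $5\tau$ of $s$, and put $z=u\cdot x_{s,t}$. Then
\[
\|u\times x_{s,t}\|\prec(1+|z|)^{1/2},\qquad\|x_{s,t}\|-z\prec1 .
\]
\end{prop}

\begin{proof}
Take $D=\La^C\xi^{1/2}$ from Corollary \ref{cor:tube} and put $a_0=2\La^{18}D/\xi$. For $a\in[a_0,1]$ and a unit vector $u'\perp u$, let $e=au+\sqrt{1-a^2}\,u'$ and $y=e\cdot x$. We work in $[s-2\tau,s+2\tau]$. By \eqref{eq:cell} and the corollary, $u\cdot x$ increases by at least $\xi\La^{-18}$ over every interval of length at least $2\ell$. Over such an interval $y$ increases by at least $a\xi\La^{-19}$.

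Suppose that $b=y_s-y_t>0$. Then $t-s<2\ell$ and $b\le\xi$. Let $t'$ minimize $y$ on $[s,s+2\tau]$, let $t_1$ maximize it on $[s-2\tau,t']$, and let $t_2$ minimize it on $[t_1,t']$. All three times lie within $2\ell$ of $s$. The value $y_{t_1}$ is maximal up to time $t_2$, the value $y_{t_2}$ is minimal from time $t_1$ on, and $y_{t_1}-y_{t_2}\ge b$. Unfolding at $t_1,t_2$ therefore increases the energy of no pair. The pairs in $[s-4\ell,s-3\ell]\times[s+3\ell,s+4\ell]$ have $B\ge b$ and $A\ge a\xi\La^{-19}$. By \eqref{eq:pairgain} and \eqref{eq:gain}, $ab\le\La^{34}$.

We have shown that $e\cdot x_{s,t}\ge-\La^{34}/a$ for all such $e$. For $a=1$ this gives $z\ge-\La^{34}$. Next take $u'$ opposite to the part of $x_{s,t}$ orthogonal to $u$, and $a=\max(a_0,(4+|z|)^{-1/2})$. This gives $\|u\times x_{s,t}\|\le2a|z|+2\La^{34}/a$. The first claim follows because $z\prec\xi$. The second follows from the first and the lower bound on $z$.
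\end{proof}

\subsection{The speed}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Proposition \ref{prop:small}, it remains to prove \eqref{eq:speed} for lags in $[t_0,\tau]$. Let $\La_1\ge\La$ be a power of $\La$ that bounds $\|x_{s,t}\|-z$ in that proposition, and put $t_0=\La_1^6$.

For $j\ge0$, let $\delta_j$ be the supremum of $\big|\|x_{s,t}\|/(v(t-s))-1\big|$ over the pairs whose lag is at least $t_0$ and lies in $(2^{-j-1}\tau,2^{-j}\tau]$, and whose distance from $\{0,T\}$ is at least $2\xi^{1.34}+2(j+1)\tau$. Only $j\le2\La$ occur. We show that w.o.p., whenever $\delta_i\le1/2$ for all $i<j$,
\begin{equation}\label{eq:gron}
\delta_j\le C\eta+o(1),\qquad\eta=\La^{-1}\sum_{i<j}\delta_i .
\end{equation}
Induction and Gronwall's inequality then give $\max_j\delta_j=o(1)$.

Let $I=[a,a+m]$ be an interval in the definition of $\delta_j$. Put $w=\|x_{a,a+m}\|/m$, and let $u$ be the direction of the block containing $a$. Apply Lemma \ref{lem:comp}(2) with $\lambda=m$, $G=(1-1/v)mw^2/2$ and
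\[
g(a+t)=\big(vt+m^{1/3}t^{2/3}-m^{1/3}(m-t)^{2/3}\big)u .
\]
The last two terms keep the new piece away from the rest of the path. Since $\log\bbP(\e^G)=\frac32\log v$, we get
\begin{equation}\label{eq:var}
\tfrac12w^2+m^{-1}\big(H(x)-\mathsf EH(x^g)\big)\le\tfrac12v^2+o(v^2+w^2).
\end{equation}
Put $\theta=\log m/\La$. We estimate the energy difference for three classes of pairs whose intervals overlap $I$.

\emph{Pairs inside $I$.} By Newton's theorem, the mean new energy at lag $t$ is at most $\alpha\min(1,1/(vt))$. The total is at most $m(\theta+o(1))v^2$. For $t\ge\La_1$, Proposition \ref{prop:small} and telescoping give $\int_a^{a+m-t}\|x_{s,s+t}\|\de s\le mt(w+3)$. Bound $V$ from below by its tangent at $vt$. For $\La_1\le t\le m\La^{-5}$, the old energy at lag $t$ is then at least
\[
\frac{\alpha m}{v^2t}\big(2v-w-o(v+w)\big).
\]
Integrate over $t$ and use $\alpha\La=v^3$. This class contributes at least $m\theta v(v-w)-m\,o(v^2+w^2)$ to $H(x)-\mathsf EH(x^g)$.

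For the other two classes we may assume that $\|\beta_{s,t}\|\le\La(1+t-s)^{1/2}$ for all $s<t$. The complementary event contributes $o(1)$.

\emph{Other pairs of lag at most $vm$.} If one time lies in $I$ and the overlap has length $\sigma\ge1$, the new distance is at least $\frac12m^{1/3}\sigma^{2/3}$. If the pair covers $I$, the new distance is at least $vm$. The new energy of this class is thus $O(vm)=o(v^2m)$, and its old energy is non-negative.

\emph{Pairs of lag $t\in[vm,\tau]$.} If this class is not empty, the induction hypothesis for an interval of length $2m$ containing $I$ gives $w\le4v$. The old distance is $r=vt(1+O(\delta_i))\ge vt/2$, where $i<j$ is the index that corresponds to $t$. If one time lies in $I$, the new distance is at least $r-5vm$. Such pairs increase the energy by $O(m)$ in total. If the pair covers $I$, the new distance is at least $r+(v-w)m=r(1+O(1/v))$. These pairs have measure $(t-m)\de t$. For $t\le\xi/\La$ we have $|V'|=\alpha(vt)^{-2}(1+O(\delta_i)+o(1))$ on the relevant range, and for larger $t$ we use \eqref{eq:Vk}. This class therefore contributes at least
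\[
m(v-w)v\big(1-\theta+O(\eta)+o(1)\big)-O(m).
\]
The bound also holds when the class is empty, since then $\theta=1+o(1)$.

Inserting the three bounds into \eqref{eq:var} gives $(w-v)^2\le C\eta v|w-v|+o(v^2+w^2)$. This implies \eqref{eq:gron}.
\end{proof}

\section{Proof of Theorem \ref{thm:dir}}

Shift time so that $i=0$, and put
\[
J=[0,n\tau],\qquad\vartheta=(n/\xi)^{1/2}.
\]
Thus $\vartheta^2$ is of order $\xi^{-0.45}$. It agrees with $\Delta$ up to a power of $\La$.

\subsection{Twisting}

Write the increments of block $i$ as $O_i\omega_i$ with $O_i\in SO(3)$. The \emph{shape} $\omega_i$ is normalized so that its endpoint lies on the positive $e_3$-axis and its position at half time lies in a fixed half-plane bounded by this axis. Then $u_i=O_ie_3$. Let $\cS$ be the $\sigma$-field generated by all shapes.

Under $\bbP$ the $O_i$ are independent, Haar distributed and independent of $\cS$. Only adjacent blocks interact. Hence under $P$, given $\cS$, the first rotation and the relative rotations $R_i=O_{i-1}^{-1}O_i$ are independent. The density of $R_i$ is proportional to $\e^{-H_i(R)}$, where $H_i$ is the interaction between blocks $i-1$ and $i$. Put $\cG_j=\sigma(\cS,O_i:i\le j)$, so that $\cF_0\subseteq\cG_0$.

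Let $\Gamma_i$ be the set of values of $R_i$ for which \eqref{eq:straight} and \eqref{eq:speed} hold on $I_{i-1}\cup I_i$, with both $u_{i-1}$ and $u_i$. This set depends only on the shapes. On it, $\|R_ie_3-e_3\|\le\eps:=\La^C\xi^{-1/2}$.

\begin{lemma}\label{lem:twist}
The following statements hold w.o.p.
\begin{enumerate}
\item $\|u_0\times E[u_n\mid\cF_0]\|\prec\xi^{-1/2}$.
\item Let $f_i\perp e_3$ be given functions of the shapes and $R_i$. Suppose that $\|f_i\|\le m_i$ for $R_i\in\Gamma_i$, where $m_i$ is $\cS$-measurable. Then
\[
\Big\|\sum_{i=1}^nO_{i-1}f_i\Big\|\prec\Big(\sum_{i=1}^nm_i^2\Big)^{1/2}.
\]
\item $\max_{0\le j\le n}\|u_j-u_0\|\prec\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the shapes. By Theorem \ref{thm:local} we may assume that $P(R_i\notin\Gamma_i\mid\cS)$ is smaller than any power of $\xi$.

Let $Z$ be the rotation by an angle $\chi$ about $e_3$, and let $R\in\Gamma_i$. Replacing $R$ by $ZR$ changes the squared distance of a pair of lag $t$ by $O_\prec(\chi(1+t))$, by \eqref{eq:straight}. For $t\ge t_0$ and small $\chi$ the energy of the pair changes by $O_\prec(\chi t^{-2})$. For $t<t_0$ it changes by $O_\prec(\chi^{1/2})$. So we can choose $\chi=\La^{-C}$ such that $H_i(ZR)\le H_i(R)+1$ on $\Gamma_i$. For unit vectors $a,b\perp e_3$, invariance of Haar measure gives
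\[
(1+\e)\,E\big[\|a-R_ib\|^2\mid\cS\big]\ge E\big[\big(\|a-R_ib\|^2+\|a-ZR_ib\|^2\big)\mathbf 1_{\Gamma_i}\mid\cS\big]\ge c\chi^2 .
\]

From now on condition each $R_i$ on $\Gamma_i$. This preserves independence and changes the law negligibly. Let $Q_i$ be the mean of $R_i$. Denote by $z^\perp$ and $z^\parallel$ the norms of the parts of a vector $z$ orthogonal and parallel to $e_3$. By the last display there is $\gamma=\La^{-C}$ with
\begin{equation}\label{eq:Q}
(Q_iz)^\perp\le(1-\gamma)z^\perp+\eps z^\parallel,\qquad(Q_iz)^\parallel\le z^\parallel+\eps z^\perp .
\end{equation}
As $\|Q_i\|\le1$, it follows that $(Q_1\cdots Q_ne_3)^\perp\le\eps/\gamma$. This proves (1).

For (2), let $\bar f_i$ be the mean of $f_i$. For $j<i$, the mean of $O_{i-1}f_i$ given $\cG_j$ is $O_jz_{j,i}$, where $z_{j,i}=Q_{j+1}\cdots Q_{i-1}\bar f_i$. Since $n\eps^2/\gamma\le1/2$, iterating \eqref{eq:Q} yields
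\[
z_{j,i}^\parallel\le2\eps m_i/\gamma,\qquad z_{j,i}^\perp\le m_i\big((1-\gamma)^{i-j-1}+2\eps^2/\gamma^2\big).
\]
The mean of the sum given $\cG_0$ is therefore $\prec(\sum m_i^2)^{1/2}$. Also $\|(R_j-Q_j)z\|\le2z^\perp+2\eps z^\parallel$. Hence the $j$-th increment of the Doob martingale of the sum is at most
\[
C\sum_{i=j}^nm_i\big((1-\gamma)^{i-j}+\eps^2/\gamma^2\big).
\]
By Young's inequality, the squares of these bounds sum to $O_\prec(\sum m_i^2)$. Azuma's inequality proves (2).

For (3), write $u_i-u_{i-1}=O_{i-1}(R_ie_3-e_3)$. The part of $R_ie_3-e_3$ parallel to $e_3$ has norm at most $\eps^2$. Apply (2) to the orthogonal part, with $m_i=\eps$.
\end{proof}

\subsection{Homogeneity of the speed}

The error $o(1)$ in \eqref{eq:speed} is too large for the final computation, so we now gain a power of $\xi$. Let $u(t)=u_i$ on $I_i$, and define
\[
y(t)=\int_0^tu(s)\cdot\mathrm dx_s,\qquad w=\frac{y(n\tau)}{n\tau},\qquad\varphi(t)=y(t)-wt .
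\]
The integral is a finite sum, and all three quantities are $\cS$-measurable. By Theorem \ref{thm:local}, $w=(1+o(1))v$ and
\begin{equation}\label{eq:y}
\|x_{s,t}\|=w(t-s)+\varphi(t)-\varphi(s)+O_\prec(1)\qquad(0<t-s\le\tau).
\end{equation}
Let $d_i$ be one plus the oscillation of $\varphi$ on $I_{i-1}\cup I_i$.

\begin{lemma}\label{lem:hom}
There is $c_1>0$ such that w.o.p.\ $\sum_{i=1}^nd_i\le n\xi^{1-c_1}$.
\end{lemma}

\begin{proof}
Put $\zeta(t)=u_0\cdot x_t-wt$. By Theorem \ref{thm:local} and Lemma \ref{lem:twist}(3), for pairs of lag $t\le\tau$ within distance $2\tau$ of $J$,
\begin{equation}\label{eq:zeta}
\|x_{s,s+t}\|-u_0\cdot x_{s,s+t}\prec1+t\vartheta^2 .
\end{equation}
By \eqref{eq:y}, it suffices to prove the lemma with $d_i$ defined from $\zeta$. Let
\[
\sigma(t)=\frac1{t^2|J|}\int_J\big(\zeta(s+t)-\zeta(s)\big)^2\de s .
\]
For $1\le t\le\tau$ we have $\sigma(t)\prec1$. Moving the ends of $J$ by at most $\tau$ changes $\sigma(t)$ by $O_\prec(1/n)$. Such errors are absorbed below, since $1/n\le\vartheta^2$.

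\emph{Permuting pieces.} Let $\xi^{1/2}\le m\le\xi/v$. Mark the points of $(a+m\mathbb Z)\cap J$, where $a\in[0,m)$. Permute the increments of the $N$ pieces between consecutive marks. By Lemma \ref{lem:comp}(1), w.o.p.\ no choice of $m$, $a$ and the permutation decreases $H$ by more than $N\La^2$. Only pairs that contain a mark contribute to the change, and at lag $t$ these have measure at most $C|J|\min(1,t/m)$.

For these pairs replace each increment by its projection on $u_0$. This can only increase the new energy. By \eqref{eq:zeta}, it increases the old energy by $O_\prec(|J|\vartheta^2)$. If a pair of lag $t$ has $\zeta$-increment $\delta$, write its projected energy as
\[
V(|wt+\delta|)=V(wt)+V'(wt)\delta+b(t,\delta).
\]
For each $t$, the first two terms have the same integral before and after the permutation. Indeed, the integral of $\delta$ over all pairs telescopes, and pairs without a mark are merely permuted. Thus, integrating over the pairs with a mark,
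\begin{equation}\label{eq:b}
\iint b(t,\delta_{\rm old})\le\iint b(t,\delta_{\rm new})+\La^C|J|\vartheta^2 .
\end{equation}
Lags below a fixed large power of $\La$ contribute $O_\prec(N)$, which is absorbed in the error. For larger lags, \eqref{eq:speed} gives $|\delta|\le vt/10$ before and after the permutation. By \eqref{eq:Vk} we then have $0\le b\le C\delta^2(vt)^{-3}$, and also $b\ge c\delta^2(vt)^{-3}$ if $t\le\xi/v$.

Average \eqref{eq:b} over a uniform offset $a$ and a uniform permutation. For $t\le m$, $\delta_{\rm new}$ is the sum of two old increments that begin or end at marks. So the mean of $|J|^{-1}\int\delta_{\rm new}^2\de s$ is at most $Cm^{-1}\int_0^tr^2\sigma(r)\de r$.

For $t>m$, pairs that leave the permuted region contribute $O_\prec(\tau)$ in total. For the other pairs, $\delta_{\rm new}$ consists of two increments as above and at most $t/m$ full pieces, sampled without replacement. The average increment of a full piece is $O_\prec(m\vartheta^2)$, by the definition of $w$. The corresponding mean is therefore at most
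\[
\frac Cm\int_0^mr^2\sigma(r)\de r+Ctm\,\sigma(m)+\La^Ct^2\vartheta^4 .
\]
Multiply by $t^{-3}$ and integrate. With a constant $C_*\ge2$ that does not depend on $\xi$, we obtain
\begin{equation}\label{eq:hole}
\int_m^{\xi/v}\sigma(t)\frac{\mathrm dt}t\le C_*\Big(\sigma(m)+\frac1m\int_1^m\sigma(t)\de t\Big)+\La^C\vartheta^2 .
\end{equation}

\emph{Decay.} We use the hole-filling argument of elliptic regularity theory. Let $c_0=1/(6C_*)$ and $A=\int_1^{\xi/v}t^{c_0-1}\sigma(t)\de t$. Multiply \eqref{eq:hole} by $m^{c_0-1}$ and integrate over $m\in[\xi^{1/2},\xi/v]$. This gives
\[
c_0^{-1}\big(A-\La^C\xi^{c_0/2}\big)\le3C_*A+1,
\]
so $A\prec\xi^{c_0/2}$.

Suppose that $d_i\ge\xi^{1/2}$. Then $\zeta$ changes by at least $\La^{-C}d_i$ between two times in $I_{i-1}\cup I_i$ at distance at most $\xi/(2v)$. Increments of $\zeta$ at lag $t$ are $\prec1+t$. So half of this change persists when both times move by $\La^{-C'}d_i$. For $3\le i\le n-1$, these pairs contribute at least $\La^{-C}\xi^{c_0-3}d_i^4$ to $|J|A$. Since always $d_i\prec\xi$, we get $\sum_id_i^4\prec n\xi^{4-c_0/2}$. H\"older's inequality finishes the proof.
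\end{proof}

\subsection{The torque}

Put $k(r)=|V'(r)|/r$. The \emph{torque} at time $t$ is
\[
M(t)=\iint_{p,q>0,\ p+q\le\tau}k(\|x_{t-p,t+q}\|)\;x_{t-p,t}\times x_{t,t+q}\de p\de q .
\]
If all increments after time $t$ are rotated about a unit vector $a$, the derivative of $H$ with respect to the angle is $a\cdot M(t)$. The next proposition says that, after averaging, the path responds to bending like an elastic rod.

\begin{prop}\label{prop:torque}
There is $c_2>0$ such that w.o.p., for all unit vectors $a\perp u_0$,
\[
\int_0^{(n-1)\tau}a\cdot M(t)\de t=\kappa\,(a\times u_0)\cdot u_n+O(\xi^{2-c_2}\vartheta),\qquad\kappa=(1+o(1))T_p .
\]
\end{prop}

\begin{proof}
The quantity $\xi^2\vartheta$ is of order $\xi^{1.775}$. By Theorem \ref{thm:local}, $M(t)\prec\xi^{1/2}$. We may therefore integrate over $J$, at the price of an error $O_\prec(\xi^{3/2})$.

\emph{Linearization.} Remove the fluctuations of the speed by setting $\tilde x_t=x_t-\int_0^tu(s)\de\varphi(s)$. With $\rho=p+q$, define
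\[
N(t)=w\iint_{\rho\le\tau}k(w\rho)\,\big(p\,\tilde x_{t,t+q}-q\,\tilde x_{t-p,t}\big)\de p\de q .
\]
We compare the integrands of $M(t)$ and $u(t)\times N(t)$. Suppose that $t-p\in I_{i-1}$ and $R_i\in\Gamma_i$. Put $u=u(t)$ and $\mu=\min(1,d_i/(1+\rho))$. Write
\[
x_{t-p,t}=(wp+\delta_-)u+r_-,\qquad\tilde x_{t-p,t}=wp\,u+\tilde r_-,\qquad\delta_-=\varphi(t)-\varphi(t-p),
\]
and define $\delta_+,r_+,\tilde r_+$ in the same way for $[t,t+q]$. From \eqref{eq:straight}, \eqref{eq:y} and $\|u_i-u_{i-1}\|\le\eps$ we get
\begin{equation}\label{eq:r}
\begin{gathered}
\delta_\pm\prec\mu(1+\rho),\qquad r_\pm,\tilde r_\pm\prec(1+\rho)^{1/2},\\
r_\pm-\tilde r_\pm\prec\mu(1+\rho)^{1/2},\qquad u\cdot\tilde r_\pm\prec1 .
\end{gathered}
\end{equation}
Moreover,
\begin{align*}
x_{t-p,t}\times x_{t,t+q}&=u\times\big((wp+\delta_-)r_+-(wq+\delta_+)r_-\big)+r_-\times r_+,\\
p\,\tilde x_{t,t+q}-q\,\tilde x_{t-p,t}&=p\,\tilde r_+-q\,\tilde r_- .
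\end{align*}
For $\rho\ge t_0$, \eqref{eq:Vk}, \eqref{eq:speed} and \eqref{eq:y} give $k(\|x_{t-p,t+q}\|)-k(w\rho)\prec\mu\rho^{-3}$. The two integrands therefore differ by a vector orthogonal to $u$ of size $O_\prec(\mu\rho^{-3/2})$, plus a vector of size $O_\prec(\rho^{-2})$. For $\rho<t_0$ both integrands are $\prec1$.

Integrate the difference over all $(t,p,q)$ with $t-p\in I_{i-1}$. The result is $O_{i-1}$ applied to a function of the shapes and $R_i$. Since $\int\mu\rho^{-1/2}\de\rho\le Cd_i^{1/2}$ and $\eps d_i^{1/2}\prec1$, it has the form
\[
O_{i-1}f_i+O_\prec(\xi),\qquad f_i\perp e_3,\qquad\|f_i\|\prec\xi d_i^{1/2}.
\]
These bounds hold for every $R_i\in\Gamma_i$, on the $\cS$-measurable event that $w=(1+o(1))v$. By Lemmas \ref{lem:twist}(2) and \ref{lem:hom},
\begin{equation}\label{eq:MN}
\int_J\big(M(t)-u(t)\times N(t)\big)\de t\prec\xi^{2-c_1/2}\vartheta+n\xi+\xi^{3/2}.
\end{equation}
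The last term accounts for the two ends of $J$.

\emph{Freezing the direction.} By \eqref{eq:r}, $N(t)\prec\xi^{1/2}$ and $u(t)\cdot N(t)\prec1$. Lemma \ref{lem:twist}(3) then gives $u_0\cdot N(t)\prec\vartheta\xi^{1/2}$. The vector $a\times(u(t)-u_0)$ has a part of size $O_\prec(\vartheta)$ parallel to $u_0$ and a part of size $O_\prec(\vartheta^2)$ orthogonal to it. Hence
\begin{equation}\label{eq:freeze}
\int_Ja\cdot\big((u(t)-u_0)\times N(t)\big)\de t\prec|J|\,\vartheta^2\xi^{1/2}\prec\xi^{1.6}.
\end{equation}

\emph{Telescoping.} The function $p\,\tilde x_{t,t+q}-q\,\tilde x_{t-p,t}$ is the $t$-derivative of
\[
p\int_t^{t+q}\tilde x_s\de s-q\int_{t-p}^t\tilde x_s\de s=\tfrac12wpq\rho\,u(t)+O_\prec\big(pq(1+\rho)^{1/2}\big).
\]
Therefore $\int_JN(t)\de t=\kappa(u_n-u_0)+O_\prec(\xi^{3/2})$, where
\[
\kappa=\frac{w^2}2\iint_{\rho\le\tau}k(w\rho)\,pq\rho\de p\de q=\frac1{12w^3}\int_0^{w\tau}r^3|V'(r)|\de r=(1+o(1))\frac{\alpha\xi^2}{4v^3}.
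\]
The last expression is $(1+o(1))T_p$. Since $a\cdot(u_0\times(u_n-u_0))=(a\times u_0)\cdot u_n$, the claim follows from \eqref{eq:MN} and \eqref{eq:freeze}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dir}]
The bound on $\max_j\|u_j-u_0\|$ is Lemma \ref{lem:twist}(3).

Let $a\perp u_0$ be an $\cF_0$-measurable unit vector, and let $F=(a\times u_0)\cdot u_n$. For $t\in[0,(n-1)\tau]$, rotating all increments after time $t$ about $a$ preserves $\bbP$, also conditionally on $\cF_0$. The derivative of $F$ with respect to the angle is $(a\times u_0)\cdot(a\times u_n)=u_0\cdot u_n$. Differentiate $\bbP(F\e^{-H}\mid\cF_0)$, which is justified because $V$ is Lipschitz. We find
\begin{equation}\label{eq:ibp}
E\big[F\,a\cdot M(t)\mid\cF_0\big]=E[u_0\cdot u_n\mid\cF_0].
\end{equation}

The right side is $1+o(1)$ w.o.p. Integrate \eqref{eq:ibp} over $t$, and insert Proposition \ref{prop:torque} and the bound $F\prec\vartheta$. Exceptional events are negligible, because all moments of $M(t)$ are polynomially bounded by Lemma \ref{lem:crude}. As $F^2\ge0$, we obtain w.o.p.
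\[
(1+o(1))\,T_p\,E[F^2\mid\cF_0]=(1+o(1))\,n\tau+O_\prec(\xi^{2-c_2}\vartheta^2).
\]
The error term is $o(n\tau)$, so $E[F^2\mid\cF_0]=\Delta+o(\Delta)$. By polarization this determines the second moments of $u_n-u_0$ in the plane orthogonal to $u_0$.

The component of $u_n-u_0$ along $u_0$ equals $-\frac12\|u_n-u_0\|^2$. It is $O_\prec(\vartheta^2)$, so it contributes $o(\Delta)$ to the second moments, and its conditional mean is $-\Delta+o(\Delta)$. By Lemma \ref{lem:twist}(1), the conditional mean of the orthogonal part is $O_\prec(\xi^{-1/2})=o(\Delta)$.
\end{proof}

\section{Application to the Debye--H\"uckel Chain}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove convergence under $P$. Sample $u_i$ in the bulk at every $n$-th block, and measure time in units of $T_p$, so that the time step is $\Delta$. The initial direction is uniform by rotation invariance. By Theorem \ref{thm:dir}, the largest jump tends to zero, and the conditional drift and covariance per unit time are $-u+o(1)$ and $\|u\|^2\mathrm{Id}-u^{\otimes2}+o(1)$. These are the coefficients of the linear equation $\mathrm dU=U\times\mathrm d\beta-U\de s$, which is well posed and whose solution is Brownian motion on the sphere. By the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}, the sampled process converges in law to $U$.

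The first claim of Theorem \ref{thm:dir} extends this convergence to all blocks in the bulk. By \eqref{eq:speed}, such a block has increment $(1+o(1))v\tau u_i$. By \eqref{eq:crude}, the two parts of the path outside the bulk have diameter $O_\prec(\xi^{1.35})=o(L_p)$. Hence the rescaled path converges to $X$ under $P$.

Next we restore the pairs with lag larger than $\tau$. We claim that
\begin{equation}\label{eq:far}
P\big(\|x_{s,t}\|\ge\xi\La^2\text{ whenever }t-s>\tau\big)\to1 .
\end{equation}
Fix $\eta>0$. For lags at least $\eta T_p$, the bound follows from the convergence to $X$ and Lemma \ref{lem:simple}, since $\xi\La^2=o(L_p)$.

For a smaller lag, intersect $[s,t]$ with $[4\ell,T-4\ell]$. This changes the increment by $o(\xi)$. Divide the resulting interval into pieces with lengths in $[\tau/2,\tau]$. By Corollary \ref{cor:tube}, each piece has an increment of norm at least $c\,\xi\La^3$. By the same corollary, the directions of these increments change outside the bulk by a total of $O_\prec(\xi^{0.35}\xi^{-2/5})=o(1)$, and inside the bulk they are within $o(1)$ of the nearby $u_i$. Now $U$ is continuous. So, with a probability that tends to one as $\xi\to\infty$ and then $\eta\to0$, the pieces of every such interval make an angle of at most $\pi/3$ with its first piece. This proves \eqref{eq:far}.

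On the event in \eqref{eq:far}, the omitted energy $H'\ge0$ is at most $\alpha T^2\e^{-\La^2}=o(1)$. Since $\mathrm d\hat\bbP_{\xi,T}/\mathrm dP=\e^{-H'}/E\e^{-H'}$, this density is bounded by $1+o(1)$ and tends to one in probability. The total variation distance between the two measures therefore tends to zero, which proves the first claim.

Finally, $\|x_T\|\le2vT=2SL_p$ w.o.p. Together with the moment bound of Lemma \ref{lem:crude}, this shows that $\|x_T\|^2/L_p^2$ is uniformly integrable under $P$, and hence under $\hat\bbP_{\xi,T}$. Its mean thus converges to
\[
\int_0^S\!\!\int_0^S\e^{-|s-s'|}\de s\de s'=2\big(S-1+\e^{-S}\big).\qedhere
\]
\end{proof}

\appendix

\section{Double Points of the Worm-Like Chain}

\begin{lemma}\label{lem:simple}
For every $\eta\in(0,S)$, almost surely $\min\{\|X_t-X_s\|:0\le s\le t-\eta,\ t\le S\}>0$.
\end{lemma}

\begin{proof}
The process $(X,U)$ has drift $u\cdot\nabla_x$ and is driven by the rotation fields on the sphere. These fields span the tangent space of the sphere. Their brackets with the drift give the $x$-directions orthogonal to $u$, and second brackets give the direction $u$. By H\"ormander's theorem \cite{Ho}, $(X_\eta,U_\eta)$ has a smooth density for a fixed starting point. The density has compact support and is therefore bounded. By rotation invariance the bound does not depend on the starting direction.

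By the Markov property at time $t-\eta$, the probability that $\|X_t-X_s\|\le2\delta$ is at most $C_\eta\delta^3$ whenever $t-s\ge\eta$. The curve $X$ is $1$-Lipschitz. If the minimum vanishes, then $\|X_t-X_s\|\le2\delta$ for one of $O(\delta^{-2})$ pairs in $\delta\mathbb Z$ with $t-s\ge\eta$. Let $\delta\to0$.
\end{proof}

\end{document}
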